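\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{On the growth of waves at an evanescent ergosurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stationary, asymptotically flat space-times whose Killing
field is causal everywhere and null somewhere. With no further symmetry
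and no assumption on the null set, we prove that the energy of linear
waves is not uniformly bounded. When the null set is a nondegenerate
ring, we show that, generically, smooth compactly supported data
concentrate a fixed amount of conserved energy on the ring, and that
their nondegenerate energy grows exactly linearly in time. This settles
two questions left open by Keir.
\end{abstract}

\maketitle

\section{Introduction}

We study linear waves on stationary space-times that are on the verge of
developing an ergoregion, and we show that the uniform energy estimate
always fails at this threshold. A related threshold appears in the work of
Datchev, Metcalfe, Shapiro, and Tohaneanu \cite{DMST}. They push a
boundary through a trapped set, find that a potential well forms, and
rule out local energy estimates by inserting the ground states of the
well into Duhamel's formula. The depth of their well is fixed by a
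conserved angular momentum. For rings, we use a similar scheme when angular momentum
is not conserved. The wave then gains momentum, its well deepens as time
passes, and a single quasimode remains accurate for all large times.

If the stationary Killing field $T$ is timelike, its conserved energy
controls all first derivatives of a wave. If $T$ is spacelike somewhere
and there is no horizon, Friedman \cite{Fr} predicted that waves grow.
Moschidis \cite{Mos} proved this under a unique continuation hypothesis.

Between these regimes, $T$ is causal everywhere but null on some set.
When that set is a timelike submanifold, it is called an
\emph{evanescent ergosurface}. Examples include supersymmetric
microstate geometries \cite{GW} and critically rotating boson stars
\cite{Gr}. Slow decay on microstate geometries was found in
\cite{ERS}, \cite{Keir2}. The best general result that we know of is due
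to Keir \cite{Keir}. Assuming a time-reversing isometry or a suitable
second Killing field, he proved that at least one of the following
occurs.
\begin{itemize}
\item[(A)] The energy seen by stationary observers can be amplified by
an arbitrarily large factor.
\item[(B)] Some wave with smooth compactly supported data concentrates a
fixed amount of energy in shrinking neighborhoods of the ergosurface.
\end{itemize}
He could guarantee (A) only in the presence of the second Killing field,
and in that case he showed that smooth compactly supported data have
bounded energy. He noted that he could neither exclude (B) in general nor
give an example of it. We prove that (A) always holds, and that (B) does
occur and is generic for rings.

Let $\Sigma$ be a connected manifold of dimension $d\ge3$ with compact,
possibly empty, boundary. Outside a compact set, $\Sigma$ is identified
with the exterior of a ball in $\R^d$. There we write $r=|x|$, and sets
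such as $\{r\le R\}$ are understood to include the compact part. On
$\R\times\Sigma$ we take a smooth metric
\[
g=-N^2dt^2+h_{jk}(dx^j+\beta^jdt)(dx^k+\beta^kdt),
\]
where $N>0$, the Riemannian metric $h$, and the vector field $\beta$ do
not depend on $t$. We assume that $\R\times\partial\Sigma$ is timelike
and that, for some $0<\sigma\le1$,
\[
\partial^\alpha(g-g_{\mathrm{Mink}})=O(r^{-\sigma-|\alpha|}),\qquad
|\alpha|\le4 .
\]
\emph{Throughout, $T=\partial_t$ is assumed to be causal}, that is,
\[
f:=-g(T,T)=N^2-|\beta|_h^2\ge0 .
\]

Divergences and the $L^2$ product $\la\cdot,\cdot\ra$ are taken with
respect to $dV=N\,d\mathrm{vol}_h$, and we write $dV=\mu\,dx$ in
coordinates. Put $b=N^{-2}\beta$ and $G=h^{-1}-N^{-2}\beta\otimes\beta$.
Relative to $h$, the form $G$ has the eigenvalue $f/N^2$ in the direction
$\beta^\flat=h(\beta,\cdot)$, and its other eigenvalues equal $1$. The
wave operator is given by
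\[
-\Box=N^{-2}\partial_t^2-L\partial_t+P_0,\qquad
Lv=b^j\partial_jv+\dv(vb),\qquad P_0v=-\dv(G\,dv).
\]
A \emph{solution} is a complex-valued $u$ with $\Box u=0$ and
$u|_{\R\times\partial\Sigma}=0$. Its nondegenerate energy is
\[
\E[u](t)=\int_\Sigma|\partial_tu|^2+|\nabla u|_h^2\,dV .
\]
The Cauchy problem is well posed in the completion $\HH$ of
$C_c^\infty(\Sigma\setminus\partial\Sigma)^2$ with respect to $\E^{1/2}$.
By Hardy's inequality, $\E[u]$ controls $u$ in $L^2_{\mathrm{loc}}$. The
conserved energy is
\[
E[u]=\int_\Sigma e[u]\,dV,\qquad
e[u]=N^{-2}|\partial_tu|^2+G(du,d\bar u)\ge0 .
\]
For functions vanishing on the boundary, the associated Hermitian form
obeys
\begin{equation}\label{duhamel}
\frac d{dt}E(u,w)=-\la\Box u,\partial_tw\ra-\la\partial_tu,\Box w\ra .
\end{equation}

Our first theorem shows that a single null point destroys the energy
estimate.

\begin{theorem}\label{GeneralThm}
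The estimate
\begin{equation}\label{bounded}
\sup_{t\ge0}\E[u](t)\lesssim\E[u](0)
\end{equation}
holds for all solutions with smooth compactly supported data if and only
if $f>0$ at every point of $\Sigma$. If $f$ vanishes somewhere, then for
a residual set of data in $\HH$ and every neighborhood $O$ of $\{f=0\}$,
\[
\limsup_{t\to+\infty}\int_O|\nabla u(t)|^2\,dV=\infty .
\]
\end{theorem}

The null point may lie on the boundary. For instance, enclose the
ergoregion of a rotating Kerr black hole in a stationary mirror of any
shape that stays away from the horizon. Then \eqref{bounded} holds
outside the mirror as long as the mirror misses the ergosurface, and it
fails as soon as they touch. This is an analogue, for boundedness, of the
bifurcation for decay in \cite{DMST}.

We call $S=\{f=0\}$ a \emph{nondegenerate ring} if it is an embedded
circle in the interior of $\Sigma$, the Hessian of $f$ is positive
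definite transversally to $S$, and $\R\times S$ is timelike. The last
condition says that $\beta^\flat$ does not annihilate $TS$. In this case a
multiplier limits the growth.

\begin{theorem}\label{UpperThm}
If $S$ is a nondegenerate ring, then all solutions satisfy
\[
\E[u](t)\lesssim\E[u](0)+tE[u],\qquad t\ge0 .
\]
\end{theorem}

Near a point of the ring, choose coordinates $(s,y)\in\R\times\R^n$,
$n=d-1$, so that $S=\{y=0\}$ and $ds=\beta^\flat$ at the points of $S$.
Then
\[
G(ds+\eta\cdot dy,\,ds+\eta\cdot dy)=q_s(y,\eta)+O(|y|^3+|\eta|^3).
\]
Near $y=\eta=0$ the left side is comparable to $f+|\eta+O(y)|^2$, so the
quadratic form $q_s$ is positive definite. It describes the potential
well. With $D=-i\partial$ and Weyl quantization, set
\[
\Omega(s)=\tfrac12\min\operatorname{spec}q_s^w(y,D_y)>0 .
\]
This number is a symplectic invariant of the Hessian of the symbol of
$P_0$ at $\beta^\flat$. Hence $\Omega$ is a well-defined smooth function
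on $S$.

\begin{theorem}\label{RingThm}
Let $S$ be a nondegenerate ring on which $\Omega$ is not constant. There
is a nonzero continuous linear functional $\Lambda$ on $\HH$ with the
following property. If $\Lambda$ does not vanish on the data of the
solution $u$, then there are $c,C>0$ so that, for all large $t$,
\begin{equation}\label{growth}
\int_{\dist(x,S)\le Ct^{-1/2}}e[u](t)\,dV\ge c,\qquad \E[u](t)\ge ct,
\end{equation}
and $\|\nabla u(t)\|_{L^\infty}\ge ct^{(d+1)/4}$. The energy of $u$ in any
compact subset of $\Sigma\setminus(S\cup\partial\Sigma)$ tends to zero.
\end{theorem}

Thus (B) holds for an open dense set of smooth compactly supported data,
and Theorem~\ref{UpperThm} is sharp. The hypothesis on $\Omega$ is open
and dense among metrics with a nondegenerate ring. Indeed, replacing
$N^2$ by $N^2+\chi f$, with $\chi\ge0$ a small bump function, raises
$\Omega$ exactly where $\chi>0$.

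For an example, use cylindrical coordinates $(\varrho,s,z)$ on $\R^3$,
with $s$ the angle, and let $S=\{\varrho=1,\,z=0\}$ and
\[
g=-dt^2+d\varrho^2+dz^2+(\varrho\,ds+v\,dt)^2 .
\]
Here $v$ is supported near $S$, $0\le v<1$ off $S$, and
$v^2=1-\kappa(s)^2\dist(x,S)^2$ close to $S$, with $\kappa>0$. One finds
$\Omega=\kappa$. If $v$ is independent of $s$, smooth compactly supported
data have bounded energy by \cite{Keir}. Any variation of $\kappa$,
however small, produces linear growth. Taking $v$ even in $s$ retains a
time-reversing isometry.

In Section~\ref{RingSec} we also obtain \eqref{growth} for an example in
which $\{f=0\}$ is a hypersurface. We do not determine when (B) holds for
general null sets, and we do not treat the Kaluza--Klein ends allowed in
\cite{Keir}.

Several ideas below come from elsewhere. Keir \cite{Keir} introduced the
strategy of running data with $E\ll\E$ backward in time. We replace his
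symmetry assumptions by a trace identity, in the spirit of Kato--Birman
theory \cite{RS}, and we exclude singular spectrum by an argument modeled
on subordinacy theory \cite{GP}. Our quasimode resembles a Gaussian beam
\cite{Ra} whose large parameter is time itself, and it is used as in
Cook's method \cite{RS}. The function $\Omega$ acts as a Hamiltonian of
degree zero. Such Hamiltonians are known to drive internal waves to high
frequency \cite{CS}, \cite{DZ}.

\section{Proof of Theorem~\ref{GeneralThm}: Amplification without symmetry}

Let $U$ be the unbounded component of $\{f>0\}\setminus\partial\Sigma$.
Fix a large $R$ with $\{r\ge R/2\}\subset U$, and fix
$\zeta\in C_c^\infty(\Sigma;[0,1])$ with $\zeta=1$ on $\{r\le2R\}$.

For $F\in C_c^\infty(\R\times U)$, let $u_F$ be the retarded minus the
advanced solution of $-\Box u=F$. These smooth solutions form a space
$\V$. It contains every solution $u$ with data in $C_c^\infty(U)^2$: take
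$F=-\Box(\chi(t)u)$, where $\chi$ rises from $0$ to $1$ on a short
interval around $t=0$.

Let $\K$ be the Hilbert space obtained by completing $\V$, modulo null
vectors, with respect to $E$. Time translation $u\mapsto u(\cdot+t)$
extends to a unitary group $e^{-itH}$ on $\K$. Since $\V\subset D(H)$ is
dense and invariant, it is a core for $H$. The map $u\mapsto\partial_tu(0)$
extends to a bounded operator $\Gamma:\K\to L^2(\Sigma)$, and
\eqref{duhamel} gives
\begin{equation}\label{pairing}
\la u_F,\psi\ra_\K=\int\la F(t),\Gamma e^{-itH}\psi\ra\,dt,\qquad
\psi\in\K .
\end{equation}
Because $e[u]\ge0$, localized energies extend to bounded quadratic forms
on $\K$. We write $E_\zeta$ for the extension of $\int\zeta e[u](0)\,dV$.

The next proposition says that if no energy is retained near the null set
in the future, then none came from there in the past.

\begin{proposition}\label{balance}
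The spectrum of $H$ is purely absolutely continuous. For each
$\psi\in\K$, the energy of $e^{-itH}\psi$ in any compact subset of $U$
tends to zero as $t\to\pm\infty$, and the limits
\[
E_\pm(\psi)=\lim_{t\to\pm\infty}E_\zeta(e^{-itH}\psi)
\]
exist. If $E_+\equiv0$, then $E_-\equiv0$.
\end{proposition}

We postpone its proof and deduce the theorem. If $f>0$ on $\Sigma$, then
$E\approx\E$ and \eqref{bounded} is clear. Conversely, assume
\eqref{bounded}. By density it holds on $\HH$.

Let $w=\partial_tu$ with $u\in\V$. Such $w$ are dense in $\K$, since $\V$
is a core and $\ker H=0$. By absolute continuity,
$w(t)=\Gamma e^{-itH}u$ tends weakly to zero in $L^2(\Sigma)$, and so do
its time derivatives. By \eqref{bounded} these functions are bounded in
$H^1$ for $t\ge0$. They therefore tend to zero in $L^2(\supp\zeta)$ as
$t\to+\infty$. The equation then gives
\[
\int\zeta G(dw,d\bar w)\,dV
=\la L\partial_tw-N^{-2}\partial_t^2w,\zeta w\ra
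-\int G(dw,d\zeta)\bar w\,dV\longrightarrow0 .
\]
Hence $E_+\equiv0$, and Proposition~\ref{balance} yields $E_-\equiv0$.

Next, multiply $\Box w=0$ by $(1-\zeta)\bar w$ and integrate by parts on
$[-t_0,0]\times\Sigma$. For all times, $w$ and its first derivatives are
bounded in $L^2(r>R)$, so the terms at $t=0$ and $t=-t_0$ are bounded.
The energy on $\supp d\zeta$ tends to zero. Thus, as $t_0\to\infty$,
\[
\frac1{t_0}\int_{-t_0}^0\int(1-\zeta)\Bigl(G(dw,d\bar w)
+2\Re(\partial_t\bar w\,b^j\partial_jw)-N^{-2}|\partial_tw|^2\Bigr)dV\,dt
\longrightarrow0 .
\]
On $\supp(1-\zeta)$ the form $G$ is uniformly positive. By the Schwarz
inequality, the time average of $\int(1-\zeta)e[w]\,dV$ is therefore at
most $C\sup_{t\le0}\|\partial_tw(t)\|_{L^2}^2+o(1)$, with $C$ independent
of $w$. Since $E_-(w)=0$, this average tends to $E[w]$. By density,
\begin{equation}\label{kinetic}
\|\psi\|_\K^2\le C\sup_{t\le0}\|\Gamma e^{-itH}\psi\|_{L^2}^2,\qquad
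\psi\in\K .
\end{equation}

Now let $u$ have data $(v,0)$ with $v\in C_c^\infty(U)$. Given $t\le0$,
let $\tilde u$ be the solution with data $(0,\partial_tu(t))$ at time
$t$. We evaluate $E(u,\tilde u)$ at times $t$ and $0$, and apply
\eqref{bounded} to $\tilde u$:
\[
\|N^{-1}\partial_tu(t)\|_{L^2}^2=\int G\bigl(dv,d\overline{\tilde u(0)}\bigr)dV
\lesssim\|G\,dv\|_{L^2}\|\partial_tu(t)\|_{L^2}.
\]
Combined with \eqref{kinetic}, this shows that
\[
\int G(dv,d\bar v)\,dV\le C\int|G\,dv|_h^2\,dV,\qquad v\in C_c^\infty(U).
\]
Rapidly oscillating $v$ give $G(\xi,\xi)\le C|G\xi|_h^2$ for all
$\xi\in T^*U$. Applied to an eigenvector with eigenvalue $f/N^2>0$, this
says that $f/N^2\ge1/C$ on $U$. So $U$ is both open and closed in
$\Sigma\setminus\partial\Sigma$, and $f>0$ on $\overline U=\Sigma$.

The last claim of the theorem follows from the uniform boundedness
principle, because $E[u]$ controls $\partial_tu$ on $\Sigma$ and
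$\nabla u$ outside $O$.

\subsection{Proof of Proposition~\ref{balance}}
For real $\omega$, put $P(\omega)=P_0+i\omega L-\omega^2N^{-2}$. This
operator is elliptic on $U$. We begin with two facts about it near
infinity.

\begin{lemma}\label{rellich}
If $\omega\ne0$, $P(\omega)v=0$ on $U$, and $v\in L^2(r>R)$, then $v=0$.
\end{lemma}

\begin{proof}
We use the following case of the Rellich type theorem of \cite{IU}; see
also \cite{Moc}. Let $a^{jk}=a^{kj}$, $m_j$, and $V$ be smooth and real
near infinity in $\R^d$, with first derivatives that are
$O(r^{-1-\sigma})$. Suppose that $a^{jk}\to\delta^{jk}$, $m_j\to0$, and
$V$ has a positive limit. Then any square integrable solution of
$(D_j+m_j)a^{jk}(D_k+m_k)v=Vv$ vanishes near infinity.

Completing the square puts $\mu P(\omega)v=0$ in this form, with
$a=\mu G$, $m=-\omega G^{-1}b$, and $V=\omega^2\mu/f$. Elliptic unique
continuation on the connected set $U$ finishes the proof.
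\end{proof}

\begin{lemma}\label{exterior}
For $\omega\ne0$ there are $R_1\ge R$ and $C$ so that, for all
$\rho\ge2R_1$ and $v\in H^2(r>R)$,
\[
\|v\|^2_{L^2(2R_1<r<\rho)}\le
C\rho\|P(\omega)v\|_{L^2(r>R)}\|v\|_{H^1(r>R)}
+C\|v\|^2_{H^1(R_1<r<2R_1)} .
\]
\end{lemma}

\begin{proof}
In this proof we use Lebesgue measure. We have
$\mu P(\omega)=-\Delta-\omega^2+Q$, where
$Q=-\partial_jc^{jk}\partial_k+i(c^j\partial_j+\partial_jc^j)+c^0$ is
symmetric. Its coefficients are $O(r^{-\sigma})$, with derivatives
$O(r^{-1-\sigma})$. As a variant of the multiplier $r/(r+\rho)$ used in
\cite{MS}, \cite{DMST}, take
\[
a(r)=r\bigl(1+(r/\rho)^\sigma\bigr)^{-1/\sigma},\qquad
M=a\partial_r+\tfrac12\dv(a\partial_r).
\]
Uniformly in $\rho$, we have $a\le\min(r,\rho)$, $0<a'\le a/r$,
$|a^{(k)}|\lesssim ar^{-k}$, and $a'\gtrsim1$ for $r\le\rho$. Moreover,
\begin{equation}\label{absorb}
ar^{-1-\sigma}=(r^{-\sigma}+\rho^{-\sigma})a' .
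\end{equation}

Let $w\in H^2$ be supported in $\{r\ge R_1\}$, and put
$\mathcal R=\int ar^{-1-\sigma}(|\nabla w|^2+|w|^2)$. Since $M$ is
skew-symmetric, integration by parts gives
\begin{align*}
\Re\la(-\Delta-\omega^2)w,Mw\ra&\ge\int a'|\nabla w|^2-C\mathcal R,\\
2|\Re\la Qw,Mw\ra|&=|\la[Q,M]w,w\ra|\le C\mathcal R,\\
\Re\la\mu P(\omega)w,a'w\ra&=\int a'(|\nabla w|^2-\omega^2|w|^2)
+O(\mathcal R).
\end{align*}
If $R_1$ is large, \eqref{absorb} lets us absorb the errors, and
\[
\Re\la\mu P(\omega)w,(M-\tfrac12a')w\ra\ge
\tfrac14\int a'(|\nabla w|^2+\omega^2|w|^2).
\]
Apply this to $w=\chi v$, where $\chi=0$ for $r\le R_1$ and $\chi=1$ for
$r\ge2R_1$. We use $a\le\rho$ for the term $\chi P(\omega)v$ and
$a\le2R_1$ for the commutator.
\end{proof}

For $\psi\in\K$, the function $\Gamma e^{-itH}\psi$ solves the wave
equation in the sense of distributions. Hence
\begin{equation}\label{pencil}
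P_0\Gamma\psi+iL\Gamma H\psi-N^{-2}\Gamma H^2\psi=0,\qquad\psi\in D(H^2).
\end{equation}
Iterating interior elliptic estimates, we obtain, for open $K\Subset U$
and $k\ge2$,
\begin{equation}\label{elliptic}
\|\Gamma\psi\|_{H^k(K)}+\|\Gamma\psi\|_{H^2(r>R)}\le
C_{K,k}\|(1+H^2)^k\psi\|_\K .
\end{equation}
Local Sobolev embeddings that lose more than $d/2$ derivatives are
Hilbert--Schmidt. So for every bounded, rapidly decreasing Borel function
$\varphi$ and every $k$,
\begin{equation}\label{HS}
\Gamma\varphi(H):\K\to H^k(K)\quad\text{is Hilbert--Schmidt.}
\end{equation}

\begin{lemma}\label{ac}
The spectrum of $H$ is purely absolutely continuous.
\end{lemma}

\begin{proof}
The inequality
$\int_U G(d\Gamma\psi,d\overline{\Gamma\psi})\,dV\le\|H\psi\|_\K^2$ holds
on $\V$, and so on $D(H)$. If $H\psi=0$, then $\Gamma\psi$ is constant on
$U$. Being in $L^2$, it vanishes there, and \eqref{pairing} gives
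$\psi=0$.

Suppose now that the spectral measure $\nu$ of some $u_F$ has a nonzero
singular part. Exhaust $U$ by open sets $K_l\Subset U$. Let $\nu_l(I)$ be
the squared Hilbert--Schmidt norm of
$\Gamma\mathbf 1_I(H):\K\to H^2(K_l)$. By \eqref{HS}, $\nu_l$ is a
locally finite measure. By differentiation of measures, there is
$\omega\ne0$ so that the intervals $I_j=[\omega-1/j,\omega+1/j]$ satisfy
\[
j\nu(I_j)\to\infty,\qquad
\sup_j\frac{\nu_l(I_j)}{\nu(I_j)}<\infty\quad\text{for each }l .
\]
Set $\psi_j=\nu(I_j)^{-1}\mathbf 1_{I_j}(H)u_F$ and $v_j=\Gamma\psi_j$.
Then $\|\psi_j\|_\K^2=1/\nu(I_j)$, and for bounded Borel $\varphi$,
\begin{equation}\label{local}
\|\Gamma\varphi(H)\psi_j\|_{H^2(K_l)}\le C_l\sup_{I_j}|\varphi| .
\end{equation}
By \eqref{pencil},
\[
P(\omega)v_j=-iL\Gamma(H-\omega)\psi_j+N^{-2}\Gamma(H^2-\omega^2)\psi_j .
\]
Thus a subsequence of $v_j$ converges in $H^1_{\mathrm{loc}}(U)$ to a
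solution of $P(\omega)v=0$. From \eqref{elliptic} we also get
\[
\|P(\omega)v_j\|_{L^2(r>R)}\|v_j\|_{H^1(r>R)}\lesssim
\frac1{j\nu(I_j)}\longrightarrow0 .
\]
Letting $j\to\infty$ and then $\rho\to\infty$ in Lemma~\ref{exterior}
shows that $v\in L^2(r>R)$. So $v=0$ by Lemma~\ref{rellich}. But
\eqref{pairing} and \eqref{local} give
\[
1=\la u_F,\psi_j\ra_\K\longrightarrow\int\la F(t),e^{-it\omega}v\ra\,dt,
\]
a contradiction. As $\V$ is dense, the lemma follows.
\end{proof}

Fix a nonzero $\varphi$ whose Fourier transform lies in $C_c^\infty(\R)$.
Then $\varphi(H)$ and its adjoint act on $u_F$ by convolving $F$ in time
with a test function. The zeros of $\varphi$ are isolated, so
$\Theta=-iH\varphi(H)$ has dense range. For $\psi\in\K$, let
\[
w_\psi(t)=\Gamma e^{-itH}\varphi(H)\psi .
\]
This function is smooth and solves the wave equation on $\R\times U$. For
$\psi\in\V$ it is the solution $\Theta\psi$. By \eqref{HS} and
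Lemma~\ref{ac}, its energy in compact subsets of $U$ tends to zero as
$t\to\pm\infty$. The decay claim of the proposition follows by density.

Solutions satisfy $\partial_te[w]+\dv J[w]=0$, where
\[
J[w]=-2\Re(\partial_t\bar w\,G\,dw)-2|\partial_tw|^2b .
\]
Define $\Phi(\psi)=\int d\zeta(J[w_\psi](0))\,dV$. By \eqref{HS}, this is
the quadratic form of a self-adjoint trace class operator on $\K$. For
$\psi\in\V$, and then for all $\psi$ by continuity,
\begin{equation}\label{flux}
E_\zeta(e^{-itH}\Theta\psi)\Big|_{t_1}^{t_2}
=\int_{t_1}^{t_2}\Phi(e^{-itH}\psi)\,dt .
\end{equation}

\begin{lemma}\label{trace}
We have $\tr\Phi=0$.
\end{lemma}

\begin{proof}
Let $(\psi_j)$ be an orthonormal basis of $\K$. By \eqref{HS}, the kernel
\[
k(p,p')=\sum_jw_{\psi_j}(p)\overline{w_{\psi_j}(p')}
\]
converges in $C^\infty((\R\times U)^2)$. It is independent of the basis.
Replacing $\psi_j$ by $e^{-itH}\psi_j$ shows that it is invariant under
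simultaneous time translation. Hence $\sum_je[w_{\psi_j}]$ and
$\bar J=\sum_jJ[w_{\psi_j}]$ do not depend on $t$, and so $\dv\bar J=0$
on $U$. In the formula $\tr\Phi=\int d\zeta(\bar J)\,dV$, we may therefore
replace $\zeta$ by a cutoff that equals $1$ on an arbitrarily large
compact set.

By \eqref{pairing} and Parseval's identity,
\[
\sum_j\Bigl|\int\la F,w_{\psi_j}\ra\,dt\Bigr|^2
=\|\varphi(H)^*u_F\|_\K^2=\int\la F',\partial_tu_{F'}\ra\,dt,
\]
where $F'$ is the convolution of $F$ in time with a fixed test function.
Let $F$ be supported in the unit ball around $(0,x)$, with $|x|$ large.
By finite speed of propagation, the right side depends only on the metric
within a fixed distance of $x$. By polarization, the same is true of $k$
near $((0,x),(0,x))$, and hence of $\bar J(x)$.

Cutting off $g-g_{\mathrm{Mink}}$ gives a stationary metric $g'$ on
$\R\times\R^d$ that equals $g$ for large $r$ and for which $T$ is
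timelike everywhere. The same construction for $g'$ produces a field
$\bar J'$ that is smooth and divergence free on all of $\R^d$. Its flux
through large spheres is zero. Since $\bar J=\bar J'$ for large $r$, the
lemma follows.
\end{proof}

We can now finish the proof of the proposition. Write
$\Phi(\psi)=\sum_k\lambda_k|\la\psi,a_k\ra_\K|^2$, with $a_k$ orthonormal
and $\sum|\lambda_k|<\infty$. By Lemma~\ref{ac}, we can identify $\K$
with a direct integral $\int^\oplus\K_\omega\,d\omega$ in which $H$ is
multiplication by $\omega$. The operators
\[
\Phi_\omega=\sum_k\lambda_k\la\,\cdot\,,a_k(\omega)\ra a_k(\omega)
\]
have integrable trace norm, and $\int\tr\Phi_\omega\,d\omega=0$ by
Lemma~\ref{trace}.

Suppose that $\|\psi(\omega)\|$ is bounded. By Plancherel's theorem,
$\Phi(e^{-itH}\psi)$ is integrable in $t$. So by \eqref{flux} the limits
$E_\pm(\Theta\psi)$ exist, and
\[
E_+(\Theta\psi)-E_-(\Theta\psi)
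=2\pi\int\la\Phi_\omega\psi(\omega),\psi(\omega)\ra\,d\omega .
\]
These vectors $\Theta\psi$ are dense, so $E_\pm$ exist on all of $\K$. If
$E_+\equiv0$, the left side is nonpositive for every bounded section
$\psi$. Then $\Phi_\omega\le0$ for almost every $\omega$. Its trace
integrates to zero, so $\Phi_\omega=0$ almost everywhere, and
$E_-\equiv0$.

\section{Proof of Theorem~\ref{UpperThm}: A multiplier along the ring}

Let $\theta=g(T,\cdot)=-f\,dt+\beta^\flat$. We first find a vector field
$Z$ on $\Sigma$, supported near $S$ and tangent to $S$, such that
\begin{equation}\label{Z}
\theta(Z)=-1,\qquad\Lie_Z\theta=0,\qquad\dv Z=0\qquad
\text{at the points of }S .
\end{equation}

As $\R\times S$ is timelike, some $Z_0$ tangent to $S$ satisfies the
first condition. Along $S$, the form $\Lie_{Z_0}\theta$ annihilates $T$
and $Z_0$. It therefore equals $d\ell$ there, for a function $\ell$ on
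$\Sigma$ that vanishes on $S$. Then $Z_1=(1+\ell)Z_0$ satisfies the first
two conditions.

The field $Z_2=G\,df$ vanishes on $S$, and
$\theta(Z_2)=fN^{-2}df(\beta)$ vanishes there to third order. By Cartan's
formula, $\Lie_{Z_2}\theta=0$ on $S$. On the other hand,
$\dv Z_2=G^{jk}\partial_j\partial_kf>0$ on $S$. Adding to $Z_1$ a suitable
function times $Z_2$, and cutting off, gives \eqref{Z}.

For small $\varepsilon>0$, the field $X=T+\varepsilon Z$ is timelike
everywhere and equals $T$ away from $S$. Its energy is thus comparable to
$\E[u]$. The time derivative of this energy is a constant multiple of the
integral of
\begin{equation}\label{bulk}
\pi(\nabla^gu,\nabla^g\bar u)-\tfrac12(\tr_g\pi)\,g(\nabla^gu,\nabla^g\bar u),
\qquad\pi=\Lie_Zg,
\end{equation}
where $\nabla^g$ is the space-time gradient.

Near $S$ we have $f\approx\dist(x,S)^2$. The tangency of $Z$ and
\eqref{Z} give
\[
\pi(T,T)=-Zf=O(f),\qquad\pi(T,\cdot)=\Lie_Z\theta=O(f^{1/2}),\qquad
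\tr_g\pi=O(f^{1/2}).
\]
Splitting the spatial differential of $u$ into a multiple
$\lambda\beta^\flat$ and an orthogonal part, we get
\[
\nabla^gu=\lambda T+X',\qquad f|\lambda|^2+|X'|^2\lesssim e[u],
\]
where $|X'|$ is measured with $dt^2+h$. Hence \eqref{bulk} is $O(e[u])$,
and integrating in time proves the theorem.

\section{Proof of Theorem~\ref{RingThm}: A well that deepens with time}
\label{RingSec}

Since $\Omega$ is a nonconstant function on a circle, there is a
coordinate arc on which
\[
\xi(s):=-\Omega'(s)\ge c>0 .
\]
We work in the coordinates $(s,y)$ near this arc. In them,
\begin{equation}\label{orders}
G^{ss}=O(|y|^2),\qquad G^{sy}=O(|y|),\qquad g^{ts}=b^s=1+O(|y|).
\end{equation}
The following quasimode is an analogue of the sequence of ground states in
\cite{DMST}. Its momentum along the ring is $t\xi(s)$.

\begin{proposition}\label{quasimode}
There is a smooth function $w=e^{-it\Omega(s)}W(t,s,y)$, $t\ge2$,
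supported in a fixed compact subset of the chart, such that
\[
\|\Box w(t)\|_{L^2}\lesssim t^{-2},\qquad\lim_{t\to\infty}E[w](t)=E_0\in(0,\infty),
\]
and, for all $j,k,\alpha,m$,
\begin{equation}\label{symbol}
|\partial_t^j\partial_s^k\partial_y^\alpha W|\lesssim
t^{\frac n4-\frac12-j+\frac{|\alpha|}2}(\log t)^k\la t^{1/2}y\ra^{-m}.
\end{equation}
\end{proposition}

As before, we first draw the consequences. By \eqref{duhamel}, for every
finite energy solution $u$ the limit
\[
\Lambda(u)=\lim_{t\to\infty}E(u,w)(t)
\]
exists, and $|\Lambda(u)-E(u,w)(t)|\lesssim t^{-1}E[u]^{1/2}$. So
$\Lambda$ is continuous on $\HH$. If $u$ has the same Cauchy data as $w$
at a large time, then $\Lambda(u)$ is close to $E_0$. Thus
$\Lambda\not\equiv0$.

Suppose that $\Lambda(u)\ne0$. By \eqref{orders} and \eqref{symbol},
$e[w]\lesssim t^{n/2}\la t^{1/2}y\ra^{-m}$. The energy of $w$ outside
$\{\dist(x,S)\le Ct^{-1/2}\}$ is therefore small, uniformly in $t$, when
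$C$ is large. The Schwarz inequality for the nonnegative density $e$ now
gives the first bound in \eqref{growth}.

The same estimates show that $\|\partial_tw\|_{L^2}\lesssim t^{-1/2}$ and
that $P_0w=e^{-it\Omega}V$, where
\[
|\partial_s^kV|\lesssim t^{\frac n4+\frac12}(\log t)^k\la t^{1/2}y\ra^{-m}.
\]
We have $E(u,w)=\la N^{-2}\partial_tu,\partial_tw\ra+\la u,P_0w\ra$, and
the first term tends to zero. In the second, we integrate by parts in $s$
using $\Omega'\ne0$. We do so once more in the term where the derivative
misses $u$. For large $t$, this yields
\[
|\Lambda(u)|\lesssim t^{\frac n4-\frac12}
\int_{\supp w(t)}|\partial_su|\la t^{1/2}y\ra^{-m}\,ds\,dy
+t^{-3/2}(\log t)^2\E[u](t)^{1/2}.
\]
The right side is $O(t^{-1/2}\E[u](t)^{1/2})$, which proves
$\E[u](t)\ge ct$. By Theorem~\ref{UpperThm}, it is also
$O(t^{-\frac n4-\frac12}\|\nabla u(t)\|_{L^\infty})+o(1)$, which proves
the pointwise bound.

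Finally, $U=\Sigma\setminus(S\cup\partial\Sigma)$, and $S$ has codimension
at least two. So $C_c^\infty(U)^2$ is dense in $\HH$, and the decay away
from $S$ follows from Proposition~\ref{balance}. This proves
Theorem~\ref{RingThm}.

The proof of \eqref{growth} used only Proposition~\ref{quasimode}, which
is local and holds for $n=1$ as well. This gives the example mentioned in
the introduction. Take $\Sigma=\R^3$ and $N=1$. Choose $h$ Euclidean near
infinity and equal to $ds^2+dz^2+dy^2$ on a neighborhood
$\mathbb T^2_{s,z}\times(-1,1)_y$ of an embedded torus. Let
$\beta=v\partial_s$ be compactly supported there, with $0\le v<1$ for
$y\ne0$ and $v^2=1-\kappa(s)^2y^2$ near $y=0$. If $\kappa>0$ is
nonconstant, we obtain a quasimode independent of $z$, and \eqref{growth}
holds with $S$ the torus.

\subsection{Proof of Proposition~\ref{quasimode}}
Set $\tau=\log t$ and $Y=t^{1/2}y$. We conjugate
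$-\Box=\mu^{-1}D_\alpha\mu g^{\alpha\beta}D_\beta$ by $e^{-it\Omega(s)}$
and pass to the variables $(\tau,s,Y)$. This amounts to the substitutions
\[
D_t\mapsto-\Omega+t^{-1}\bigl(D_\tau+\tfrac12Y\cdot D_Y\bigr),\quad
D_s\mapsto t\xi+D_s,\quad D_y\mapsto t^{1/2}D_Y,\quad y\mapsto t^{-1/2}Y .
\]
Expanding the coefficients in $y$ and using \eqref{orders}, we obtain
\begin{equation}\label{expansion}
-e^{it\Omega}\,\Box\,e^{-it\Omega}\sim
t\LL_0+t^{1/2}\LL_1+\LL_2+t^{-1/2}\LL_3+\cdots .
\end{equation}
The $\LL_j$ are differential operators in $(\tau,s,Y)$. Their
coefficients are independent of $\tau$, smooth in $s$, and polynomial in
$Y$. The Taylor remainders carry the next power of $t^{-1/2}$ and have
polynomially bounded coefficients. The leading term is
\[
\LL_0=q_s^w(\xi Y,D_Y)-2\Omega\xi .
\]
The substitutions also show the following.
\begin{enumerate}
\item $\LL_1$ contains neither $D_\tau$ nor $D_s$, and it is odd under
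$Y\mapsto-Y$.
\item $\LL_2=2\xi D_\tau+(\partial_\xi\LL_0)D_s+\LL_2'$, where $\LL_2'$
contains neither $D_\tau$ nor $D_s$.
\end{enumerate}
Indeed, the substitutions are invariant under
$(t^{1/2},Y)\mapsto(-t^{1/2},-Y)$. The derivative $D_s$ enters only
through $t(\xi+t^{-1}D_s)$, and $D_\tau$ first appears through
$2g^{ts}D_tD_s$.

By scaling and the definition of $\Omega$, the lowest eigenvalue of
$\LL_0$ is zero for \emph{every} value of the parameter $\xi>0$. It is
simple, with a normalized Gaussian eigenfunction $\phi_0(s,Y)$ that is
even in $Y$ and smooth in $s$. Differentiating the eigenvalue in $\xi$
gives
\begin{equation}\label{nodrift}
\la(\partial_\xi\LL_0)\phi_0,\phi_0\ra_{L^2_Y}=0 .
\end{equation}
This cancellation keeps the wave from drifting off the arc on which it
gains momentum.

On Schwartz functions orthogonal to $\phi_0$, the oscillator $\LL_0$ has
an inverse that depends smoothly on $s$. By parity we may define
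$\phi_1=-\LL_0^{-1}\LL_1\phi_0$. For scalar functions $a(\tau,s)$, (2)
and \eqref{nodrift} give
\begin{equation}\label{transport}
\la\LL_2(a\phi_0)+a\LL_1\phi_1,\phi_0\ra_{L^2_Y}
=-2i\xi\bigl(\partial_\tau a-\gamma(s)a\bigr)
\end{equation}
with a smooth complex-valued function $\gamma$.

Fix a nonzero test function $a_0(s)$ on the arc. Let $\mathcal P$ be the
space of polynomials in $\tau$ whose coefficients are smooth functions of
$s$, supported in $\supp a_0$, with values in $\mathcal S(\R^n_Y)$. Let
$\chi(y)$ be a cutoff equal to $1$ near $y=0$.

\begin{lemma}\label{formal}
For each $m$, there are finitely many $W_k\in\mathcal P$ so that
\begin{equation}\label{ansatz}
w=\chi(y)e^{-it\Omega(s)}t^{\gamma(s)}
\Bigl(a_0\phi_0+\sum_{k\ge1}t^{-k/2}W_k\Bigr)
\end{equation}
satisfies $\|\Box w(t)\|_{L^2}\lesssim t^{-m}$.
\end{lemma}

\begin{proof}
Each $\LL_j$ preserves the spaces $t^{\gamma-k/2}\mathcal P$. Let $k\ge0$,
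and apply \eqref{expansion} to
\[
t^{\gamma-k/2}\bigl(a\phi_0+t^{-1/2}a\phi_1+t^{-1}W'\bigr),\qquad
a\phi_0,\,W'\in\mathcal P .
\]
The terms of order $t^{\gamma-k/2+1}$ and $t^{\gamma-k/2+1/2}$ vanish. By
\eqref{transport}, the coefficient of $t^{\gamma-k/2}$ has
$\phi_0$-component
\[
-2i\xi\bigl(\partial_\tau a-\tfrac k2a\bigr).
\]
Its component orthogonal to $\phi_0$ can be prescribed freely by the
choice of $W'$.

For $k=0$, take $a=a_0$ and choose $W'$ so that the whole coefficient
vanishes. For $k\ge1$, the operator $\partial_\tau-k/2$ is invertible on
polynomials in $\tau$. We can therefore choose $a$ and $W'$ to cancel the
error of order $t^{\gamma-k/2}$ left by the earlier steps. Each step gains
a factor $t^{-1/2}$, up to logarithms, so finitely many steps suffice.
The cutoff contributes $O(t^{-\infty})$, since all profiles are Schwartz
in $Y$.
\end{proof}

It remains to find the size of $w$. Conservation of energy determines it
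without any computation of $\LL_1$ or $\LL_2'$.

\begin{lemma}\label{exponent}
We have $\Re\gamma\equiv\frac n4-\frac12$.
\end{lemma}

\begin{proof}
Put $p(s)=2\Re\gamma(s)+1-n/2$. Let $p_-$ and $p_+$ be its minimum and
maximum on $\supp a_0$. Since
$\la q_s^w(\xi Y,D_Y)\phi_0,\phi_0\ra=2\Omega\xi$, the function
\eqref{ansatz} satisfies
\begin{equation}\label{wenergy}
E[w](t)=\int2\Omega\xi\,\mu(s,0)|a_0|^2t^{p(s)}\,ds+O(t^{p_+-1/3}).
\end{equation}
Suppose that $p(s_0)\ne0$. Choose $a_0$ supported so close to $s_0$ that
$p$ has a strict sign on its support and $p_+-p_-<1/4$. Then
$t^{p_-}\lesssim E[w](t)\lesssim t^{p_+}$ for large $t$.

By \eqref{duhamel}, $E[w](t)^{1/2}$ converges to a finite limit at the
rate $t^{1-m}$. This is impossible if $p_->0$. If $p_+<0$, the limit is
zero, so $t^{p_-}\lesssim t^{2-2m}$. That is false for large $m$.
\end{proof}

Now take $m=2$ in Lemma~\ref{formal}. By Lemma~\ref{exponent} and
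\eqref{wenergy}, $E[w](t)$ has a positive finite limit. The bounds
\eqref{symbol} follow by differentiating \eqref{ansatz}. This completes
the proof of Proposition~\ref{quasimode}.

\end{document}
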